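\documentclass[a4paper,reqno]{amsart}
\usepackage{amsfonts,amssymb}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\e}{\varepsilon}
\newcommand{\Om}{\Omega}
\newcommand{\om}{\omega}
\newcommand{\Ga}{\Gamma}
\newcommand{\R}{{\mathbb R}}
\newcommand{\Rn}{{\R}^n}
\newcommand{\Rm}{{\R}^m}
\newcommand{\DD}{{\mathbb D}}
\newcommand{\hn}{{\mathcal H}^{n-1}}
\newcommand{\E}{{\mathcal E}}
\newcommand{\W}{{\mathcal W}}
\newcommand{\F}{{\mathcal F}}
\newcommand{\G}{{\mathcal G}}
\newcommand{\K}{{\mathcal K}}
\newcommand{\V}{{\mathcal V}}
\newcommand{\PP}{{\mathcal P}}
\newcommand{\BB}{{\mathcal B}}
\newcommand{\NN}{{\mathcal N}}
\newcommand{\Rp}{{\mathcal R}}
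\newcommand{\mm}{{\mathfrak m}}
\newcommand{\one}{{\mathbf 1}}
\newcommand{\wto}{\rightharpoonup}
\newcommand{\sm}{\setminus}
\newcommand{\sub}{\mathrel{\widetilde\subset}}
\newcommand{\res}{\mathbin{\llcorner}}

\title[Quasistatic crack growth in arbitrary dimension]
{Quasistatic crack growth in linearized and finite elasticity in arbitrary dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the Francfort--Marigo model of brittle fracture has a time-continuous evolution in linearized elasticity in every dimension $n\ge2$, with no restriction on the geometry of the cracks and no confining force. This was known only for $n=2$. The same theorem covers finite elasticity and contains the existence theorem of Dal Maso, Francfort, and Toader. The main tool is a separation property of jump sets in $GSBD^p$, which takes the place of the coarea formula.
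\end{abstract}
\maketitle

{\small
\noindent{\bf Keywords:} brittle fracture, quasistatic evolution, linearized elasticity, functions of bounded deformation, jump transfer, quasiconvexity.

\smallskip
\noindent{\bf 2020 Mathematics Subject Classification:} 74R10, 49J45, 49Q20, 35R35.
}

\section{INTRODUCTION}

This paper is concerned with the existence of solutions to the variational model of brittle fracture of Francfort and Marigo \cite{FM}. Dal Maso, Francfort, and Toader \cite{DFT} proved existence in every dimension under two coercivity hypotheses: the bulk energy controls the whole deformation gradient, and a confining force acts on the whole body. We obtain the same conclusion when the bulk energy controls only the symmetrized gradient, and when the confining force acts on an arbitrary part of the body, possibly empty. In particular we cover three-dimensional linearized elasticity driven by a boundary displacement.

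Let us recall the model. The body occupies a bounded Lipschitz open set $\Om\subset\Rn$. A configuration is a pair $(u,\Ga)$, where the crack $\Ga\subset\overline\Om$ is a rectifiable set and the field $u$ may jump only on $\Ga$. At time $t$ we require $u=\psi(t)$ on the uncracked part of the Dirichlet boundary. The energy is
$$
\E(t)(u,\Ga):=\int_\Om W(x,\DD u)\,dx+\K(\Ga)-\F(t)(u)-\G(t)(u)\,.
$$
Here $\DD u$ is the gradient $\nabla u$ in finite elasticity and its symmetric part $e(u)$ in linearized elasticity, $W$ is quasiconvex with growth $p>1$, $\K$ is a heterogeneous and anisotropic surface energy, and $\F$, $\G$ are the potentials of the body and surface forces. A quasistatic evolution is a map $t\mapsto(u(t),\Ga(t))$ with three properties:
\begin{itemize}
\item[(a)] no configuration whose crack contains $\Ga(t)$ has less energy at time $t$;
\item[(b)] the crack increases with time;
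\item[(c)] the variation of the energy is balanced by the power of the loading.
\end{itemize}

Our main result, Theorem~\ref{main}, states that every configuration satisfying (a) at time $0$ is the starting point of such an evolution. For instance, let $\mathbb C$ be a positive definite elasticity tensor and let $\psi$ be absolutely continuous with values in $H^1(\Om;\Rn)$. For $W(\xi)=\frac12\mathbb C\xi:\xi$ and no applied forces we obtain, for every $n\ge2$, an evolution with $u(t)\in GSBD^2(\Om)$ which satisfies (a), (b), and
$$
\E(u(t),\Ga(t))=\E(u(0),\Ga(0))+\int_0^t\!\int_\Om\mathbb Ce(u(s)):e(\dot\psi(s))\,dx\,ds\,.
$$

The first existence theorems, due to Dal Maso and Toader \cite{DT} for antiplane shear and to Chambolle \cite{Ch} for planar elasticity, concern plane cracks with a bounded number of components. Francfort and Larsen \cite{FL} treated arbitrary cracks in the scalar case by means of their jump transfer theorem, on which \cite{DFT} also relies. Dal Maso and Lazzaroni \cite{DL} added a non-interpenetration constraint, which we do not consider.

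The result closest to ours is that of Friedrich and Solombrino \cite{FS}. They proved existence in linearized elasticity for $n=2$, with a quadratic energy, constant toughness, and no applied forces, and left the case $n\ge3$ open. The obstacle is that the proof of the jump transfer theorem uses the coarea formula, which has no counterpart for $e(u)$. In \cite{FS} this is overcome through Friedrich's piecewise Korn inequality \cite{Fr1}, which is available only in the plane; see \cite{La} and \cite{DF} for recent accounts. The static problem, in contrast, is well understood in all dimensions, thanks to the Korn inequality of Cagnetti, Chambolle, and Scardia \cite{CCS} and to the density and compactness theorems of Chambolle and Crismale \cite{CC1,CC2}. We use all three. It is the compactness theorem that allows us to dispense with the confining force; see \cite{Fr2,FeS} for its analogues in $GSBV$.

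The new ingredient is the Separation Theorem~\ref{sep}. Suppose that $u_k$ converges in a ball to a step function, that $e(u_k)\to0$ in $L^p$, and that the area of the jump sets $J_{u_k}$ tends to $M<+\infty$. Let $h$ be the area that must be added to $J_{u_k}$, in the limit, to disconnect the two halves of the ball. We prove that $h=0$.

To do so we consider the best constant $\gamma$ in the inequality $h\le\gamma M$ and show that, if it is positive, it can be lowered. We stop at the largest dyadic cubes in which $\nabla u_k$ is too big on a small fraction $\tau$ of the volume. Outside these cubes the full gradient is small in $L^1$. Inside each of them $u_k$ is nearly piecewise rigid, and some pieces rotate quickly. We assign to these pieces the value $1/2$, halfway between the values $0$ and $1$ that mark the two sides of the cut. This halves the cost of their boundary. By the isoperimetric inequality the gain is of order $\tau^{1-1/n}M$, while the errors are of order $\tau M$.

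The rest of the proof follows the time discretization scheme of \cite{DFT}. The cracks converge in a variant of the $\sigma$-convergence of Giacomini and Ponsiglione \cite{GP} (Section~\ref{sets}). The separation theorem (Section~\ref{separation}) shows that the limit crack contains the jumps of the limit displacements. A jump transfer theorem then gives (a) (Section~\ref{preliminary}), and (c) is proved in Sections~\ref{discrete} and~\ref{proof}.

As in \cite{FL,DFT,FS}, our solutions are weak: we do not prove that $\Ga(t)$ is closed up to a negligible set. For unrestricted cracks this seems to be known only in two-dimensional antiplane shear \cite{BG}. Nor do we prove a piecewise Korn inequality for $n\ge3$.

\section{SPACES OF FUNCTIONS WITH BOUNDED DEFORMATION}\label{spaces}

We fix $n\ge2$ and $1<p<+\infty$, and set $n':=n/(n-1)$. We write $|E|$ for the Lebesgue measure, $\partial^*E$ for the essential boundary, $B$ for the unit ball of $\Rn$, $c_n$ for the volume of the unit ball of $\R^{n-1}$, and $H(x,\nu):=\{y:(y-x)\cdot\nu>0\}$. The notation $S\sub S'$ means $\hn(S\sm S')=0$. A \emph{rectifiable set} is a countably $(\hn,n-1)$-rectifiable Borel set $S$ with $\hn(S)<+\infty$. Its unit normal is $\nu_S$, and ``a.e.\ on $S$'' refers to $\hn$.

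We use freely the theory of $BV$ functions and Caccioppoli partitions in \cite{AFP}. If $g\in BV(U;[0,1])$ and $S\subset U$ is rectifiable, then
\begin{equation}\label{DgS}
Dg\res S=(g^+-g^-)\,\nu_S\,\hn\res S\,,\qquad |g^+-g^-|\le1\,.
\end{equation}
If $\mu$ is a finite positive measure and $S$ is rectifiable, the limit
$$
d_\mu(x):=\lim_{r\to0}\frac{\mu(\overline B_r(x))}{c_nr^{n-1}}
$$
exists and is finite a.e.\ on $S$, and $\mu\ge d_\mu\hn\res S$.

Let $U$ be a bounded open set with Lipschitz boundary. We treat two cases together:
\begin{itemize}
\item[(FE)] $m\ge1$, $X(U):=GSBV^p(U;\Rm)$, and $\DD u:=\nabla u$;
\item[(LE)] $m=n$, $X(U):=GSBD^p(U)$, and $\DD u:=e(u)$.
\end{itemize}
For these spaces, and for the jump set $J_u$ and the traces of their elements, see \cite{DFT} and \cite{DM}. A sequence is \emph{bounded in} $X(U)$ if $\|\DD u_k\|_p+\hn(J_{u_k})$ is bounded. A \emph{rigid motion} is an affine map $a$ with $\DD a=0$, that is, a constant in case (FE). If $a\ne0$, its zero set has dimension at most $n-2$. We fix a norm $\|\cdot\|$ on affine maps.

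Multiplication by $\one_E$, with $E$ of finite perimeter, preserves $X(U)$ and adds at most $\partial^*E$ to the jump set. Multiplication by smooth functions preserves $X(U)\cap L^p$. Moreover $GSBV^p(U;\Rn)\subset GSBD^p(U)$, and functions in $GSBD^p(U)$ have an approximate gradient $\nabla u$ a.e.\ \cite{CCS}.

\begin{theorem}[\cite{CCS}]\label{korn}
Let $U$ be connected. There is $C=C(p,U)$ such that for every $u\in GSBD^p(U)$ there are a set $\om\subset U$, a function $w\in W^{1,p}(U;\Rn)$ with $w=u$ on $U\sm\om$, and an affine map $a$ with $e(a)=0$, such that
$$
\hn(\partial^*\om)\le C\hn(J_u)\,,\qquad \|w-a\|_{W^{1,p}(U)}\le C\|e(u)\|_p\,.
$$
\end{theorem}

\begin{remark}\label{kornrem}
The same holds in case (FE), with $a$ constant and $\nabla u$ in place of $e(u)$. Indeed, apply the theorem to each function $u^ie_1$. If $|\om|\ge|U|/2$ we may take $\om=U$ and $w=a=0$. Otherwise $|\nabla a|\le C\|\nabla u\|_p$, so $a$ can be replaced by a constant. In both cases a function in $X(U)$ with $\hn(J_u)=0$ belongs to $W^{1,p}$.

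If $U=Q$ is a cube of side $\ell$, the isoperimetric inequality and $|\om|\le\ell^n$ give
\begin{equation}\label{omega}
|\om|\le C\min\{\hn(J_u\cap Q)^{n'},\ \ell\,\hn(J_u\cap Q)\}\,.
\end{equation}
By scaling and Chebyshev's inequality, the matrix $A_Q:=\nabla a$ satisfies
\begin{equation}\label{weakkorn}
|Q\cap\{|\nabla u-A_Q|\ge s\}|\le|\om|+Cs^{-p}\int_Q|e(u)|^p\,dx\qquad\hbox{for every }s>0\,.
\end{equation}
\end{remark}

\begin{theorem}[{\cite[Theorem 1.1]{CC1}}]\label{density}
For every $u\in GSBD^p(U)$ there are $u_k\in SBV(U;\Rn)\cap L^\infty$, with $\nabla u_k\in L^\infty$, such that $u_k\to u$ in measure, $e(u_k)\to e(u)$ in $L^p$, and $\hn(J_{u_k}\triangle J_u)\to0$.
\end{theorem}

We call $W(x,\xi)$ a \emph{bulk density} on $U$ if it is a Carath\'eodory function, quasiconvex in $\xi$, and
$$
a_0|\xi|^p-b_0(x)\le W(x,\xi)\le a_1|\xi|^p+b_1(x)
$$
with $a_0,a_1>0$ and $b_0,b_1\in L^1(U)$. In case (LE) the matrix $\xi$ is symmetric, and quasiconvexity refers to $A\mapsto W(x,(A+A^T)/2)$.

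\begin{theorem}\label{comp}
Let $u_k$ be bounded in $X(U)$. For a subsequence there are a Caccioppoli partition $(P_j)$ of $U$, rigid motions $a_k^j$, and $u\in X(U)$ such that
\begin{equation}\label{conv}
u_k-a_k^j\to u\ \hbox{ a.e.\ in }P_j\,,\qquad \|a_k^i-a_k^j\|\to\infty\ \hbox{ for }i\ne j\,,
\end{equation}
$\DD u_k\wto\DD u$ in $L^p$, $\hn(J_u)\le\liminf_k\hn(J_{u_k})$ in case {\rm(LE)}, and
$$
\int_UW(x,\DD u)\,dx\le\liminf_{k\to\infty}\int_UW(x,\DD u_k)\,dx
$$
for every bulk density $W$.
\end{theorem}

\begin{proof}
In case (LE) this is \cite[Theorems 1.1 and 1.2]{CC2}; in the second theorem take a constant surface density and let it tend to $0$.

In case (FE) apply the result to $u_k^ie_1$. The last $n-1$ components of the resulting affine maps converge. By skew-symmetry their gradients converge, so the maps can be replaced by constants. Take the common refinement of the $m$ partitions. Then $u_k-\sum_ja^j_k\one_{P_j}$ is bounded in $GSBV^p$ and converges a.e., and we conclude by the theorems of Ambrosio \cite{A} and Kristensen \cite{Kr}; see \cite[Theorems 2.7 and 2.8]{DFT}.
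\end{proof}

\begin{lemma}\label{grad}
Let $v_k$ be bounded in $GSBD^p(U)$, with $\|e(v_k)\|_p\to0$. If $v_k\to0$ in measure on a set $P\subset U$, then $\nabla v_k\to0$ in measure on $P$.
\end{lemma}

\begin{proof}
The dyadic cubes $Q\subset U$ of side $\ell$ with $|Q\cap P|\ge|Q|/2$ cover $P$ up to a set whose measure vanishes as $\ell\to0$. On such a cube let $\om_k^Q$, $a_k^Q$ be given by Theorem~\ref{korn}. Along the indices with $|\om_k^Q|\le|Q|/4$ the maps $a^Q_k$ tend to $0$ uniformly on subsets of $Q$ of measure at least $|Q|/8$. Hence $a_k^Q\to0$ and $\|\nabla v_k\|_{p,Q\sm\om_k^Q}\to0$ along these indices. So, for every $s>0$ and along the whole sequence,
$$
|Q\cap\{|\nabla v_k|>s\}|\le4|\om_k^Q|+o(1)\,.
$$
By (\ref{omega}) we have $\sum_Q|\om_k^Q|\le C\ell$. Let $k\to\infty$ and then $\ell\to0$.
\end{proof}

\section{FORMULATION OF THE PROBLEM}\label{formulation}

\subsection{The body and its cracks}
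Let $\Om_B\subset\Om\subset\Rn$ be bounded open sets with Lipschitz boundary. The set $\overline\Om_B$ is the brittle part, and $\Om_B=\Om$ is allowed. Let $\partial_S\Om\subset\partial_N\Om$ be closed subsets of $\partial\Om$ with $\partial_S\Om\cap\overline\Om_B=\emptyset$, and let $\partial_D\Om:=\partial\Om\sm\partial_N\Om$. The class $\Rp$ of admissible cracks consists of the rectifiable sets $\Ga\sub\overline\Om_B$. For every rectifiable set we define
$$
\K(\Ga):=\int_{\Ga\sm\partial_N\Om}\kappa(x,\nu_\Ga)\,d\hn\,.
$$
Here $\kappa\colon\Rn{\times}\Rn\to\R$ is lower semicontinuous, each $\kappa(x,\cdot)$ is a norm, and $\kappa_1|\nu|\le\kappa(x,\nu)\le\kappa_2|\nu|$ with $\kappa_1,\kappa_2>0$.

\subsection{The bulk energy}
Let $W$ be a bulk density on $\Om$, of class $C^1$ in $\xi$, and let $\W(\Phi):=\int_\Om W(x,\Phi)\,dx$. Rank-one convexity gives $|\partial_\xi W(x,\xi)|\le a_2|\xi|^{p-1}+b_2(x)$ with $b_2\in L^{p/(p-1)}(\Om)$. Thus $\W$ is of class $C^1$ on $L^p$, and its differential $\partial\W$ is bounded on bounded sets.

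\subsection{The applied forces}
The body forces act on a measurable set $\Om_F\subset\Om$ and the surface forces on $\partial_S\Om$. Either set may be empty. We fix a Lipschitz open set $\Om_S\subset\Om\sm\overline\Om_B$ with $\partial_S\Om\subset\partial\Om_S$, empty if $\partial_S\Om=\emptyset$. We require each connected component of $\Om_S$ to be \emph{anchored}: either it meets $\Om_F$ in a set of positive measure, or its boundary meets $\partial_D\Om\sm\overline\Om_B$ in a set of positive $\hn$-measure. This is automatic if $\Om_F=\Om$.

Let $q>1$, and let $\bar q>1$ be such that the trace operator from $W^{1,p}(\Om_S)$ to $L^{\bar q}(\partial_S\Om)$ is compact. The potentials
$$
\F(t)(u):=\int_{\Om_F}F(t,x,u)\,dx\,,\qquad \G(t)(u):=\int_{\partial_S\Om}G(t,x,u)\,d\hn\,,\qquad t\in[0,T]\,,
$$
have integrands that are measurable in $x$ and $C^1$ in the last variable. We assume the following.
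\begin{itemize}
\item[(H1)] $\F(t)$ and $\G(t)$ are of class $C^1$ on $L^q(\Om_F;\Rm)$ and $L^{\bar q}(\partial_S\Om;\Rm)$. Their differentials $\partial\F(t)$, $\partial\G(t)$ are obtained by differentiating under the integral. The functionals and their differentials are bounded on bounded sets, uniformly in $t$.
\item[(H2)] For some $\alpha,\beta>0$ we have $-\F(t)(u)\ge\alpha\|u\|_q^q-\beta$ and $-\G(t)(u)\ge-\beta(1+\|u\|_{\bar q})$. Moreover $\F(t)$ is upper semicontinuous on $L^q$ for a.e.\ convergence.
\item[(H3)] $\F(t)(u)=\F(0)(u)+\int_0^t\dot\F(s)(u)\,ds$ for suitable functionals $\dot\F(s)$. There are $\dot q\in[1,q)$ and, for every $R$, a function $\lambda_R\in L^1(0,T)$ such that for a.e.\ $s$
$$
|\dot\F(s)(u)|\le\lambda_R(s)\,,\qquad|\dot\F(s)(u)-\dot\F(s)(v)|\le\lambda_R(s)\|u-v\|_{\dot q}
$$
whenever $\|u\|_q,\|v\|_q\le R$. The same holds for $\G$, with $\bar q$ in place of both $q$ and $\dot q$.
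\end{itemize}

\subsection{Minimum energy configurations}
The boundary datum $\psi$ is absolutely continuous from $[0,T]$ into $W^{1,p}(\Om;\Rm)\cap L^q(\Om_F;\Rm)$. For $\Ga\in\Rp$ we set
$$
AD(\psi(t),\Ga):=\{u\in X(\Om)\cap L^q(\Om_F;\Rm):J_u\sub\Ga,\ u=\psi(t)\hbox{ a.e.\ on }\partial_D\Om\sm\Ga\}\,,
$$
and for $u$ in this set
$$
\E^{el}(t)(u):=\W(\DD u)-\F(t)(u)-\G(t)(u)\,,\qquad \E(t)(u,\Ga):=\E^{el}(t)(u)+\K(\Ga)\,.
$$
The pair $(u,\Ga)$ is a \emph{minimum energy configuration at time $t$} if $\E(t)(u,\Ga)\le\E(t)(u',\Ga')$ whenever $\Ga\sub\Ga'\in\Rp$ and $u'\in AD(\psi(t),\Ga')$. The next theorem, proved in Section~\ref{preliminary}, provides such pairs.

\begin{theorem}\label{existmin}
For every $t\in[0,T]$ and $\Ga_0\in\Rp$, the functional $\E(t)(u,\Ga)$ attains its minimum among the pairs with $\Ga_0\sub\Ga\in\Rp$ and $u\in AD(\psi(t),\Ga)$.
\end{theorem}

\subsection{Quasistatic evolution}
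For a.e.\ $t$ the power of the loading is
\begin{align*}
\PP(t,u):={}&\langle\partial\W(\DD u),\DD\dot\psi(t)\rangle-\langle\partial\F(t)(u),\dot\psi(t)\rangle-\dot\F(t)(u)\\
&-\langle\partial\G(t)(u),\dot\psi(t)\rangle-\dot\G(t)(u)\,.
\end{align*}
As in \cite{DFT}, a map $t\mapsto(u(t),\Ga(t))$ on $[0,T]$ is a \emph{quasistatic evolution} if
\begin{itemize}
\item[(a)] $(u(t),\Ga(t))$ is a minimum energy configuration at time $t$, for every $t$;
\item[(b)] $\Ga(s)\sub\Ga(t)$ for $s<t$;
\item[(c)] $E(t):=\E(t)(u(t),\Ga(t))$ is absolutely continuous and $\dot E(t)=\PP(t,u(t))$ for a.e.\ $t$.
\end{itemize}

\begin{theorem}\label{main}
In both cases {\rm(FE)} and {\rm(LE)}, for every minimum energy configuration $(u_0,\Ga_0)$ at time $0$ there is a quasistatic evolution with $(u(0),\Ga(0))=(u_0,\Ga_0)$.
\end{theorem}

\begin{remark}
The hypotheses of \cite{DFT} imply (H1)--(H3) with $\Om_F=\Om$, so case (FE) contains \cite[Theorem 3.13]{DFT} for $n\ge2$. The problem studied in \cite{FS} is case (LE) with $n=p=2$, $W$ quadratic, $\kappa(x,\nu)=|\nu|$, and $\Om_F=\partial_S\Om=\emptyset$. Some restriction on $F$ is unavoidable. If a nonzero constant force acts on a ball in $\Om_B$, detaching and translating the ball sends the energy to $-\infty$, and no configuration satisfies~(a).
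\end{remark}

\section{A CONVERGENCE OF SETS}\label{sets}

The notion introduced here is a pointwise variant of the $\sigma$-convergence of \cite{GP}. We include the short proofs of the properties we need. For a rectifiable set $\Ga$, a unit vector $\nu$, and $L\ge1$, let
\begin{equation}\label{mL}
\mm_L(\Ga;x,\nu,r):=\inf_g\Big\{\frac{|Dg|(B_r(x)\sm\Ga)}{r^{n-1}}+\frac L{r^n}\int_{B_r(x)}|g-\one_{H(x,\nu)}|\,dy\Big\}\,,
\end{equation}
where $g$ varies in $BV(B_r(x);[0,1])$, and let $\mm:=\mm_1$. This quantity is bounded by $L|B|$, even in $\nu$, and nonincreasing in $\Ga$.

\begin{definition}
Let $\Ga_k$ be rectifiable sets with $\hn(\Ga_k)$ bounded. The sequence \emph{separates along} a rectifiable set $S$ if
\begin{equation}\label{cut}
\lim_{r\to0}\limsup_{k\to\infty}\mm(\Ga_k;x,\nu_S(x),r)=0\qquad\hbox{for a.e.\ }x\in S\,.
\end{equation}
It \emph{$\sigma$-converges} to $\Ga$ if it separates along $\Ga$, and $S\sub\Ga$ whenever some subsequence separates along $S$.
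\end{definition}

\begin{remark}\label{const}
If $S\sub\Ga_k$ for every $k$, then $\Ga_k$ separates along $S$. Indeed, a.e.\ point of $S$ is a density point of $S$ in some $C^1$ hypersurface, and we can take for $g$ the characteristic function of one side of it.
\end{remark}

\begin{theorem}\label{lsc}
If $\Ga_k$ separates along $S$ and $O$ is open, then
$$
\int_{S\cap O}\kappa(x,\nu_S)\,d\hn\le\liminf_{k\to\infty}\int_{\Ga_k\cap O}\kappa(x,\nu_{\Ga_k})\,d\hn\,.
$$
\end{theorem}

\begin{proof}
We may assume that the lower limit is a limit and that the measures $\mu_k:=\kappa(\cdot,\nu_{\Ga_k})\hn\res(\Ga_k\cap O)$ converge weakly$^*$ to $\mu$. It suffices to show $d_\mu(x)\ge\kappa(x,\nu)$, with $\nu:=\nu_S(x)$, at each $x\in S\cap O$ where (\ref{cut}) holds and $d_\mu(x)$ exists.

Choose $r_j\to0$ and $k_j\to\infty$ with $\mm(\Ga_{k_j};x,\nu,r_j)\to0$ and $r_j^{1-n}\mu_{k_j}(B_{r_j}(x))\le c_nd_\mu(x)+o(1)$. Rescaling almost optimal competitors we obtain $g_j\to\one_{H(0,\nu)}$ in $L^1(B)$. Given $\e>0$, we have $\kappa(x,\cdot)\le(1+\e)\kappa(y,\cdot)$ for $y$ near $x$, because $\kappa$ is lower semicontinuous and the unit sphere is compact. By (\ref{DgS}) and the lower semicontinuity of the anisotropic total variation,
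$$
c_n\kappa(x,\nu)\le\liminf_{j\to\infty}\int_B\kappa\Big(x,\frac{dDg_j}{d|Dg_j|}\Big)\,d|Dg_j|\le(1+\e)\,c_nd_\mu(x)\,.\qedhere
$$
\end{proof}

\begin{theorem}\label{helly}
Let $t\mapsto\Ga_k(t)$ be increasing on $[0,T]$, with $\hn(\Ga_k(t))$ bounded in $k$ and $t$. There are a subsequence and an increasing function $t\mapsto\Ga(t)$ such that $\Ga_k(t)$ $\sigma$-converges to $\Ga(t)$ for every $t$.
\end{theorem}

\begin{proof}
The functions $t\mapsto\mm(\Ga_k(t);x,\nu,r)$ are monotone and uniformly bounded. By Helly's theorem we may assume that they converge for every $t$ and every $(x,\nu,r)$ in a countable dense set. If $B_r(x)\subset B_{r'}(x')$ and $r'\le2r$, restriction of competitors gives
$$
\mm(\Ga;x,\nu,r)\le2^n\mm(\Ga;x',\nu',r')+r^{-n}|B_r(x)\cap(H(x,\nu)\triangle H(x',\nu'))|\,.
$$
We use this twice, with an element of the dense set approaching $(x,\nu,3r/2)$, and find
$$
\limsup_{k\to\infty}\mm(\Ga_k(t);x,\nu,r)\le4^n\liminf_{k\to\infty}\mm(\Ga_k(t);x,\nu,2r)
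$$
for all $t,x,\nu,r$. Hence $\Ga_k(t)$ separates along a set as soon as a subsequence does. The class of these sets is stable under finite unions, and their measures are bounded by Theorem~\ref{lsc}. Let $\Ga(t)$ be the union of a sequence in the class whose measures tend to the supremum. It is the largest element of the class up to null sets, and so it is the $\sigma$-limit. It increases with $t$ because the class does.
\end{proof}

\section{THE SEPARATION THEOREM}\label{separation}

\begin{theorem}\label{sep}
Let $u_k$ be bounded in $X(U)$ and let $P_j$, $a_k^j$, $u$ satisfy {\rm(\ref{conv})}. Then a subsequence of $J_{u_k}$ separates along
$$
S:=J_u\cup\bigcup_j(U\cap\partial^*P_j)\,.
$$
\end{theorem}

\subsection{Reduction to flat sequences}
A sequence $u_k\in GSBD^p(B)$ is \emph{flat} if, for some vector $b\ne0$ and some half-space $H=H(0,\nu)$,
$$
u_k\to b\one_H\hbox{ in measure}\,,\qquad\|e(u_k)\|_p\to0\,,\qquad\hn(J_{u_k})\to M<+\infty\,.
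$$
Its \emph{gap} is
$$
h:=\inf\Big\{\liminf_{k\to\infty}|Dg_k|(B\sm J_{u_k}):g_k\in BV(B;[0,1]),\ g_k\to\one_H\hbox{ in }L^1(B)\Big\}\,.
$$
We have $h\le c_n\le M$, the second inequality by Theorem~\ref{comp}. Let $\gamma\in[0,1]$ be the supremum of $h/M$ over all flat sequences. We shall prove that $\gamma=0$.

A sequence as in Theorem~\ref{sep} is \emph{prepared} if the measures $\hn\res J_{u_k}$ and $|\DD u_k|^pdx$ converge weakly$^*$, say to $\mu$ and $\mu'$, and if $(a_k^i-a_k^j)/\|a_k^i-a_k^j\|$ has a limit $a^{ij}$ for all $i\ne j$. A prepared subsequence always exists.

\begin{lemma}\label{blowup}
For a prepared sequence and for a.e.\ $x\in S$ we have $d_\mu(x)\ge1$ and
\begin{equation}\label{bu}
\limsup_{r\to0}\limsup_{k\to\infty}\mm_L(J_{u_k};x,\nu_S(x),r)\le\gamma\,c_nd_\mu(x)\qquad\hbox{for every }L\ge1\,.
\end{equation}
\end{lemma}

\begin{proof}
At a.e.\ $x\in S$ the densities $d_\mu(x)$, $d_{\mu'}(x)$ are finite and, by \cite[Theorem 4.17]{AFP}, one of two cases occurs. In the first, $x\in J_u$ and some $P_j$ has density $1$ at $x$; we set $v_k:=u_k-a_k^j-u^-(x)$. In the second, two sets $P_i$, $P_j$ blow up at $x$ to complementary half-spaces and $a^{ij}(x)\ne0$; we set $v_k:=(u_k-a_k^j)/\|a_k^i-a_k^j\|$, which tends to $a^{ij}$ on $P_i$ and to $0$ on $P_j$.

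In both cases $v_k$ converges a.e.\ on a set of density $1$ at $x$, and the blow-up of the limit at $x$ is $b\one_{H(0,\nu)}$, with $b\ne0$ and $\nu=\pm\nu_S(x)$. In case (FE) we replace $v_k$ by $(v_k\cdot b)e_1$, and $b$ by $|b|^2e_1$. Then $v_k\in GSBD^p(U)$, $J_{v_k}\sub J_{u_k}$, and $|e(v_k)|\le C|\DD u_k|$ for large $k$.

Choose $r_l\to0$ and $k_l\to\infty$ realizing the left-hand side of (\ref{bu}). We can take $k_l$ so large that $z_l(y):=v_{k_l}(x+r_ly)$ converges to $b\one_{H(0,\nu)}$ in measure on $B$, that $\hn(J_{z_l})\le c_nd_\mu(x)+o(1)$, and that
$$
\int_B|e(z_l)|^p\,dy\le Cr_l^{p-n}\big(\mu'(\overline B_{r_l}(x))+r_l^{n-1}\big)\le Cr_l^{p-1}\,.
$$
A subsequence of $z_l$ is flat, with $c_n\le M\le c_nd_\mu(x)$. By scaling, the left-hand side of (\ref{bu}) does not exceed its gap, which is at most $\gamma M$.
\end{proof}

\begin{lemma}\label{patch}
Consider a prepared sequence. Let $g\colon U\to[0,1]$ be constant on each $P_j$ and take finitely many values, and let $0\le\varphi\in C_c(U)$. There are $g_k\in BV(U;[0,1])$ with $g_k\to g$ in $L^1(U)$ and
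$$
\limsup_{k\to\infty}\int_{U\sm J_{u_k}}\varphi\,d|Dg_k|\le\gamma\int_{J_g}\varphi\,|g^+-g^-|\,d_\mu\,d\hn\,.
$$
\end{lemma}

\begin{proof}
The function $g$ is a finite convex combination of characteristic functions of its superlevel sets, and $|g^+-g^-|$ is the same combination of their jumps. So we may assume that $g=\one_E$, where $E$ is a union of sets $P_j$. Then $S_E:=U\cap\partial^*E\sub S$.

Let $\e\in(0,1)$ and $L:=\e^{-2}$. For a.e.\ $x\in S_E$, with inner normal $\nu$, and for all small $r$, the ball $B_r=B_r(x)$ is compactly contained in $U$, the oscillation of $\varphi$ on it is at most $\e$, and
\begin{gather*}
\limsup_{k}\mm_L(J_{u_k};x,\nu,r)<\gamma c_nd_\mu(x)+\e\,,\qquad|B_r\cap(E\triangle H(x,\nu))|\le\e^2r^n\,,\\
\hn(S_E\cap\overline B_r\sm B_{(1-\e)r})\le C\e r^{n-1}\,,\qquad c_nd_\mu(x)r^{n-1}\le(1+\e)\int_{S_E\cap B_r}d_\mu\,d\hn\,.
\end{gather*}
Finitely many disjoint closed balls $\overline B_{r_i}(x_i)$ of this kind cover $S_E$ up to a set of measure $\e$. We have $\sum_ir_i^{n-1}\le\sum_id_\mu(x_i)r_i^{n-1}\le C$, with $C$ independent of $\e$. For large $k$ let $g_k^i$ be a competitor in (\ref{mL}) with value less than $\gamma c_nd_\mu(x_i)+\e$. Then
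$$
\int_{B_{r_i}(x_i)}|g_k^i-\one_E|\,dx\le C\e^2d_\mu(x_i)\,r_i^n\,.
$$
Let $\eta_i$ be a cut-off function between $B_{(1-\e)r_i}(x_i)$ and $B_{r_i}(x_i)$, with $|\nabla\eta_i|\le2/(\e r_i)$, and set $g_k:=\one_E+\sum_i\eta_i(g_k^i-\one_E)$. Then $\|g_k-\one_E\|_1\le C\e$ and
$$
|Dg_k|\le\Big(1-\sum_i\eta_i\Big)\hn\res S_E+\sum_i|\nabla\eta_i|\,|g_k^i-\one_E|\,dx+\sum_i\eta_i|Dg_k^i|\,.
$$
The first two measures have mass at most $C\e$. The integral of $\varphi$ on $U\sm J_{u_k}$ with respect to the third is at most $\gamma\int_{S_E}\varphi\,d_\mu\,d\hn+C\e$. A diagonal argument completes the proof.
\end{proof}

\subsection{The gain due to rotating pieces}
Let $Q_0:=(-1,2)^n$. For $A\ge1$ let $\Phi_A$ be the set of functions $\varphi\colon\Rn\to[0,1]$ which vanish outside $Q_0$ and for which $\varphi^{1/n}$ is $A$-Lipschitz. This set is compact for uniform convergence, and
\begin{equation}\label{phiA}
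|\nabla\varphi|\le nA\,\varphi^{1/n'}\qquad\hbox{for }\varphi\in\Phi_A\,.
\end{equation}

\begin{lemma}\label{gain}
Suppose that $\gamma>0$. There are $c_1,C_1>0$, depending only on $n$, $A$, $\gamma$, such that for every $\tau\in(0,1)$ there is $\delta>0$ with the following property. Let $\varphi\in\Phi_A$, $u\in GSBD^p(Q_0)$, and $f:=\Theta\circ u$, where $\Theta\colon\Rn\to[0,1]$ is $\delta$-Lipschitz. If
$$
\int_{\{\varphi>0\}}|e(u)|^p\,dx\le\delta\,,\qquad|\{\varphi>0\}\cap\{|\nabla u|>2^{-1/p}\}|\le\tau\,,
$$
then some $g\in BV(Q_0;[0,1])$ satisfies
\begin{multline}\label{local}
\int_{Q_0\sm J_u}\varphi\,d|Dg|+\int_{Q_0}|g-f|\,|\nabla\varphi|\,dx\\
\le\gamma\int_{J_u}\varphi\,d\hn-c_1\|\varphi\one_{\{|\nabla u|>1\}}\|_{n'}+C_1\tau^{1+1/n'}\,.
\end{multline}
\end{lemma}

\begin{proof}
The constants $c_1$, $C_1$ are specified below, and $C$ depends only on $n$, $A$, $\gamma$. Suppose that for some $\tau$ the statement fails for $\delta=1/k$, with data $\varphi_k$, $u_k$, $\Theta_k$, $f_k$. Since (\ref{local}) fails for $g=0$, the integrals $\int_{J_{u_k}}\varphi_k\,d\hn$ are bounded. We may assume that $\varphi_k\to\varphi\in\Phi_A$ uniformly. Fix $t\in(0,1)$ and a Lipschitz open set $V$, possibly empty, with $\{\varphi\ge t\}\subset V\subset\subset\{\varphi>0\}$. Then $\varphi_k/\varphi\to1$ uniformly on $V$, and so $k^{1/p}u_k$ is bounded in $GSBD^p(V)$.

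Apply Theorem~\ref{comp} to this sequence and pass to a prepared subsequence, with partition $(P_j)$ and limit measure $\mu$. Dividing by $k^{1/p}$, we find affine maps $a_k^j$ with $e(a_k^j)=0$ and $u_k-a_k^j\to0$ a.e.\ in $P_j$. We may assume that $|\nabla a_k^j|\to\alpha_j\in[0,+\infty]$ and $\Theta_k(a_k^j(0))\to s_j\in[0,1]$. By Lemma~\ref{grad}, $|\nabla u_k|\to\alpha_j$ in measure on $P_j$. Let $E$ be the union of the sets $P_j$ with $\alpha_j\ge1$, and let $Y:=\|\varphi\one_E\|_{n'}$. Since $2^{-1/p}<1$, and since $\varphi<t$ outside $V$,
\begin{equation}\label{EY}
|E|\le\tau\,,\qquad\limsup_{k\to\infty}\|\varphi_k\one_{\{|\nabla u_k|>1\}}\|_{n'}\le Y+Ct\,.
\end{equation}
On the remaining sets $P_j$ we have $f_k\to s_j$ a.e., because $\nabla a_k^j$ is bounded and $\Theta_k$ is $1/k$-Lipschitz.

Define $g:=1/2$ on $E$ and $g:=t\lfloor s_j/t\rfloor$ on each remaining $P_j$. The jump of $g$ is at most $1$ everywhere, and at most $1/2$ on $\partial^*E$. Let $\eta:=\min\{1,(\varphi/t-1)^+\}$. This function has compact support in $V$, equals $1$ where $\varphi\ge2t$, and satisfies $\varphi|\nabla\eta|\le2|\nabla\varphi|\one_{\{\varphi<2t\}}$. By Lemma~\ref{patch}, and since $d_\mu\ge1$ on $V\cap\partial^*E$, there are $g_k\to g$ in $L^1(V)$ with
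$$
\limsup_{k\to\infty}\int_{V\sm J_{u_k}}\eta\varphi\,d|Dg_k|\le\gamma\int_V\eta\varphi\,d\mu-\frac\gamma2\int_{\partial^*E}\eta\varphi\,d\hn\,.
$$
Moreover $\int_V\eta\varphi\,d\mu\le\liminf_k\int_{J_{u_k}}\varphi_k\,d\hn$.

Let $T_k$ be the left-hand side of (\ref{local}) for the $k$-th data and the competitor $\eta g_k$, minus $\gamma\int_{J_{u_k}}\varphi_k\,d\hn$. By (\ref{phiA}), the term with $\nabla\eta$ and the part of the second integral where $\varphi<2t$ contribute at most $Ct^{1/n'}$ in the limit. On $\{\varphi\ge2t\}\sm E$ the limit of $|\eta g_k-f_k|$ is at most $t$. Hence
\begin{equation}\label{Tk}
\limsup_{k\to\infty}T_k\le-\frac\gamma2\int_{\partial^*E}\eta\varphi\,d\hn+nA\int_E\varphi^{1/n'}dx+Ct^{1/n'}\,.
\end{equation}
The Sobolev inequality in $BV(\Rn)$, with constant $C_S$, applied to $\eta\varphi\one_E$ gives
$$
Y\le C_S\int_{\partial^*E}\eta\varphi\,d\hn+C\int_E\varphi^{1/n'}dx+Ct\,.
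$$
With $c_1:=\gamma/(4C_S)$, the right-hand side of (\ref{Tk}) is therefore at most $-2c_1Y+C\int_E\varphi^{1/n'}dx+Ct^{1/n'}$. By (\ref{EY}) and the inequalities of H\"older and Young,
$$
C\int_E\varphi^{1/n'}dx\le CY^{1/n'}\tau^{1-1/(n')^2}\le c_1Y+C_2\tau^{1+1/n'}\,,
$$
where $C_2=C_2(n,A,\gamma)$. Using (\ref{EY}) once more, we obtain
$$
\limsup_{k\to\infty}\big(T_k+c_1\|\varphi_k\one_{\{|\nabla u_k|>1\}}\|_{n'}\big)\le C_2\tau^{1+1/n'}+Ct^{1/n'}\,.
$$
For $C_1:=2C_2$ and $t$ small this contradicts the failure of (\ref{local}).
\end{proof}

\subsection{The stopping time argument}

\begin{proposition}\label{zero}
We have $\gamma=0$.
\end{proposition}

\begin{proof}
Suppose that $\gamma>0$. Let $A=A(n)$ be the constant found in Step~3. Let $\tau\in(0,6^{-n})$, to be chosen in Step~5, and let $\delta$ correspond to $6^n\tau$ in Lemma~\ref{gain}. The constants $c,C>0$ depend only on $n$, $p$, $\gamma$.

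Take a flat sequence $u_k$, with data $b$, $H$, $M$, $h$. By Theorem~\ref{density} we may assume that $u_k\in SBV\cap L^\infty$ and $\nabla u_k\in L^\infty$; by (\ref{DgS}) this does not change $h$. We extend $u_k$ by $0$ outside $B$. As $M\ge c_n$, the extension satisfies $\hn(J_{u_k})\le CM$ for large $k$. By Lemma~\ref{grad}, applied on the two halves of $B$, we have $\nabla u_k\to0$ in measure. Let
$$
\Theta(z):=(1-|z-b|/|b|)^+\,,\qquad f_k:=\Theta\circ u_k\in SBV(\Rn)\,,
$$
so that $f_k\to\one_H$ in $L^1(B)$. Fix $\rho\in(0,1)$. From now on $k$ is large and omitted from the notation, and $o(1)$ refers to $k\to\infty$.

\smallskip
\emph{Step 1. The stopping cubes.} A dyadic cube $Q$ of side $\ell=\ell_Q\le1$ is \emph{bad} if
\begin{equation}\label{bad}
|Q\cap\{|\nabla u|>\ell^{-1/p}\}|>\tau\ell^n\qquad\hbox{or}\qquad\int_Q|e(u)|^p\,dx>6^{-n}\delta\,\ell^{n-1}\,.
\end{equation}
There are finitely many bad cubes, since $\nabla u$ is bounded and has compact support. Their largest side is $o(1)$. Let $\BB$ be the family of maximal bad cubes, which are disjoint. We claim that
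\begin{equation}\label{count}
\sum_{Q\in\BB}\ell_Q^{n-1}\le C\tau^{-1/n'}M+o(1)\,.
\end{equation}
The cubes of $\BB$ satisfying the second condition in (\ref{bad}) contribute $o(1)$. Let $Q\in\BB$ satisfy the first. Its parent is not bad, so both $Q\cap\{|\nabla u|>\ell^{-1/p}\}$ and $Q\cap\{|\nabla u|\le(2\ell)^{-1/p}\}$ have measure at least $\tau\ell^n$. On one of these sets $|\nabla u-A_Q|\ge c\ell^{-1/p}$. By (\ref{omega}) and (\ref{weakkorn}),
$$
\tau\ell^n\le C\hn(J_u\cap Q)^{n'}+C\ell\int_Q|e(u)|^p\,dx\,.
$$
Thus $\ell^{n-1}\le C\tau^{-1/n'}\hn(J_u\cap Q)+C\tau^{-1}\int_Q|e(u)|^p\,dx$, and (\ref{count}) follows.

\smallskip
\emph{Step 2. The gradient outside the bad cubes.} Let $Z$ be the complement of their union. We claim that
\begin{equation}\label{good}
\int_Z|\nabla f|\,dx=o(1)\,.
\end{equation}
If a dyadic cube $Q$ of side $\ell\le1$ is not bad, then
$$
|Q\cap\{|\nabla u|>3\ell^{-1/p}\}|\le|Q\cap\{|\nabla u-A_Q|\ge\ell^{-1/p}\}|\,.
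$$
This is an inclusion if $|A_Q|\le2\ell^{-1/p}$. Otherwise the right-hand side is at least $(1-\tau)\ell^n$ and the left-hand side at most $\tau\ell^n$. These cubes cover $Z$, so (\ref{omega}) and (\ref{weakkorn}) give
$$
|Z\cap\{|\nabla u|>3\ell^{-1/p}\}|\le C\ell\,\big(M+\|e(u)\|_p^p\big)
$$
for every dyadic $\ell\le1$. Hence $|Z\cap\{|\nabla u|>s\}|\le CMs^{-p}$ for $s\ge3$. Since $p>1$, the functions $\one_Z\nabla u$ are equi-integrable. They are supported in $\overline B$ and tend to $0$ in measure, which proves (\ref{good}).

\smallskip
\emph{Step 3. A partition of unity.} We treat the larger cubes first, as in the construction of Harvey and Polking \cite{HP}. For a dyadic cube $Q$ let $\beta_Q(x):=(1-{\rm dist}_\infty(x,Q)/\ell_Q)^+$ and $\chi_Q:=\beta_Q^n/\sum_{Q'}\beta_{Q'}^n$, the sum being over the dyadic cubes of the same side. Then $\chi_Q\ge3^{-n}$ on $Q$, and $\chi_Q=0$ outside the open concentric cube $3Q$. For a fixed side $\ell$, the map $x\mapsto(\chi_Q^{1/n}(x))_Q$ is $C(n)/\ell$-Lipschitz for the norm $(\sum_Q|y_Q|^n)^{1/n}$. So the $n$-th root of any partial sum of these $\chi_Q$ is $C(n)/\ell$-Lipschitz.

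Let $\NN$ be the family of dyadic cubes contained in $3Q'$ for some $Q'\in\BB$ of the same side. Let $\zeta_j$ be the sum of $\chi_Q$ over the cubes $Q\in\NN$ of side $2^{-j}$. Then $\zeta_j=1$ on the cubes $Q'\in\BB$ of side $2^{-j}$, and $\zeta_j=0$ outside the corresponding open cubes $5Q'$. Set
$$
\varphi_Q:=\chi_Q\prod_{i<j}(1-\zeta_i)\quad\hbox{for }Q\in\NN,\ \ell_Q=2^{-j}\,,\qquad w:=\prod_j(1-\zeta_j)\,.
$$
Then $w+\sum_{Q\in\NN}\varphi_Q=1$ and $w=0$ outside $Z$. The Lipschitz constant of $\varphi_Q^{1/n}$ is at most $C(n)\sum_{i\le j}2^i\le A/\ell_Q$, with $A=A(n)$.

We say that $Q\in\BB$ is \emph{free} if it does not meet $5Q'$ for any larger $Q'\in\BB$. In that case $\varphi_Q\ge3^{-n}$ on $Q$. If $Q$ meets $5Q'$ and $\ell_{Q'}\ge2\ell_Q$, then $11Q\subset11Q'$. By iteration, every bad cube is contained in $11Q'$ for some free $Q'$. Put
$$
\Sigma:=\sum\{\ell_Q^{n-1}:Q\hbox{ free},\ 3Q\subset B\}\,.
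$$

\smallskip
\emph{Step 4. Two competitors.} Let $Q=x_Q+\ell[0,1)^n\in\NN$. The function $\varphi_Q$ vanishes on every bad cube of side $2\ell$. So $\{\varphi_Q>0\}$ is covered by at most $3^n$ cubes of side $2\ell$ that are not bad, and
$$
\int_{\{\varphi_Q>0\}}|e(u)|^p\,dx\le\delta\ell^{n-1}\,,\qquad|\{\varphi_Q>0\}\cap\{|\nabla u|>(2\ell)^{-1/p}\}|\le6^n\tau\ell^n\,.
$$
We apply Lemma~\ref{gain} to the weight $\varphi_Q(x_Q+\ell y)$, to the function $\ell^{1/p-1}u(x_Q+\ell y)$, and to $z\mapsto\Theta(\ell^{1-1/p}z)$. The last map is $\delta$-Lipschitz because $\ell=o(1)$. Scaling back, we obtain $g_Q\in BV(3Q;[0,1])$ with
$$
\int_{3Q\sm J_u}\varphi_Q\,d|Dg_Q|+\int_{3Q}|g_Q-f|\,|\nabla\varphi_Q|\,dx
\le\gamma\int_{J_u}\varphi_Q\,d\hn-s_Q+C\tau^{1+1/n'}\ell^{n-1}\,.
$$
Here $s_Q\ge0$ always, and $s_Q\ge c\tau^{1/n'}\ell^{n-1}$ if $Q$ is free and satisfies the first condition in (\ref{bad}).

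The first competitor is $g:=wf+\sum_Q\varphi_Qg_Q$. It takes values in $[0,1]$ and
$$
Dg=w\,Df+\sum_Q\varphi_Q\,Dg_Q+\sum_Q(g_Q-f)\nabla\varphi_Q\,dx\,.
$$
Only cubes with $3Q\subset B$ contribute on $B_\rho$. We sum the previous inequality over all such cubes. Since $\sum_Q\varphi_Q\le1$ and $J_f\sub J_u$, (\ref{count}) and (\ref{good}) give
\begin{equation}\label{first}
|Dg|(B_\rho\sm J_u)\le\gamma M-c\tau^{1/n'}\Sigma+C\tau M+o(1)\,.
\end{equation}

The second competitor $g'$ equals $0$ on the cubes $11Q$, with $Q$ free and $3Q\subset B$, and equals $f$ elsewhere. These cubes cover $B_\rho\sm Z$, so by (\ref{good})
\begin{equation}\label{second}
|Dg'|(B_\rho\sm J_u)\le C_3\Sigma+o(1)\,,\qquad C_3=C_3(n)\,.
\end{equation}
By (\ref{count}), and since the sides of the bad cubes are $o(1)$, both $g$ and $g'$ differ from $f$ on a set of measure $o(1)$.

\smallskip
\emph{Step 5. Conclusion.} Let $g_k:=g'$ if $C_3\Sigma\le\gamma M/2$, and $g_k:=g$ otherwise. Then $g_k\to\one_H$ in $L^1(B)$, and (\ref{first}), (\ref{second}) yield
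$$
\limsup_{k\to\infty}|Dg_k|(B_\rho\sm J_{u_k})\le\gamma'M\,,\qquad\gamma':=\max\{\gamma/2,\ \gamma-c\tau^{1/n'}+C\tau\}\,.
$$
As $1/n'<1$, we can fix $\tau=\tau(n,p,\gamma)$ so that $\gamma'<\gamma$. Let $\eta$ be a cut-off function between $B_{\rho^2}$ and $B_\rho$. The functions $\eta g_k+(1-\eta)\one_H$ show that $h\le\gamma'M+C(1-\rho)$. Letting $\rho\to1$ we find $h\le\gamma'M$ for every flat sequence. This contradicts the definition of $\gamma$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{sep}]
Pass to a prepared subsequence and apply Lemma~\ref{blowup} and Proposition~\ref{zero}.
\end{proof}

\section{PRELIMINARY RESULTS}\label{preliminary}

We return to the setting of Section~\ref{formulation}. Let $\Om_0$ be an open ball containing $\overline\Om$, and let $\Ga^N:=\Ga\cup\partial_N\Om$. Let $\V$ be the space of functions $v\in X(\Om_0)\cap L^q(\Om_F;\Rm)$ with $v=0$ outside $\Om$ and $J_v\sub\overline\Om_B\cup\partial_N\Om$. We set
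$$
|v|_\V:=\|\DD v\|_p+\|v\|_{q,\Om_F}\,,\qquad I(t,v):=\E^{el}(t)(\psi(t)+v)\,.
$$
A function $u$ belongs to $AD(\psi(t),\Ga)$ if and only if $v:=u-\psi(t)$, extended by $0$, belongs to $\V$ and $J_v\sub\Ga^N$. In this case $(u,\Ga)$ is a minimum energy configuration if and only if
\begin{equation}\label{stable}
I(t,v)\le I(t,w)+\K(J_w\sm\Ga)\qquad\hbox{for every }w\in\V\,,
\end{equation}
and we then say that $(v,\Ga)$ is \emph{stable} at time $t$.

By Remark~\ref{kornrem}, on each component of $\Om_S$ a function $v\in\V$ is within $C\|\DD v\|_p$ of a rigid motion in $W^{1,p}$. As the component is anchored, the norm of this rigid motion is at most $C|v|_\V$. Hence
\begin{equation}\label{OmS}
\|v\|_{W^{1,p}(\Om_S)}\le C|v|_\V\,.
\end{equation}
Thus $I(t,\cdot)$ is continuous for the seminorm $|\cdot|_\V$. By (H1), (H2), and Young's inequality,
\begin{equation}\label{coerc}
I(t,v)\ge c\big(\|\DD v\|_p^p+\|v\|_{q,\Om_F}^q\big)-C\,,\qquad I(t,0)\le C\,.
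\end{equation}
Taking $w=0$ in (\ref{stable}), we see that there is $R_0$ such that $|v|_\V\le R_0$ for all stable pairs.

For cracks in $\Rp$ we write $\Ga_k\to\Ga$ if $\Ga_k^N$ $\sigma$-converges to $\Ga^N$. By Remark~\ref{const} and Theorem~\ref{lsc}, every $\sigma$-limit of sets $\Ga_k^N$ lies between $\partial_N\Om$ and the closed set $\overline\Om_B\cup\partial_N\Om$, so it has this form. Theorem~\ref{lsc} also gives
\begin{equation}\label{lscK}
\Ga_k\to\Ga\quad\Longrightarrow\quad\K(\Ga)\le\liminf_{k\to\infty}\K(\Ga_k)\,.
\end{equation}

\subsection{Jump transfer}
The next theorem is modelled on \cite[Theorem 2.1]{FL}. Where \cite{FL} and \cite{FS} reflect the competitor across the crack, we make it rigid on both sides.

\begin{theorem}\label{transfer}
Let $\Ga_k\to\Ga$ in $\Rp$. For every $v\in\V$ there are $v_k\in\V$ such that
$$
|v_k-v|_\V\to0\,,\qquad\hn\big((J_{v_k}\sm\Ga_k^N)\sm(J_v\sm\Ga)\big)\to0\,.
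$$
\end{theorem}

\begin{proof}
Let $S:=(J_v\cap\Ga)\sm\partial_N\Om$ and $\e\in(0,1/4)$. We claim that for a.e.\ $x\in S$, for all small $r$, and for all large $k$ (depending on $r$), there is $v_k\in\V$, equal to $v$ outside $B_r=B_r(x)$, such that
\begin{equation}\label{claim}
\|\DD(v_k-v)\|_p^p+\|v_k-v\|_{q,\Om_F}^q+\hn(J_{v_k}\cap\overline B_r\sm\Ga_k)\le C(n)\,\e r^{n-1}\,.
\end{equation}
Granting this, we cover $S$ up to measure $\e$ by finitely many disjoint closed balls of this kind with $r^{n-1}\le C\hn(S\cap B_r)$, and modify $v$ in each of them. Outside the balls, $J_v\sm\Ga_k^N$ is contained in $S\cup(J_v\sm\Ga)$. The theorem then follows by summing (\ref{claim}) and by a diagonal argument.

To prove the claim, fix $x\in S\cap\overline\Om_B$ such that (\ref{cut}) holds for $\Ga_k^N$, the set $J_v$ has an approximate tangent plane at $x$ with normal $\nu$, and
\begin{equation}\label{small}
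\int_{B_r}|\DD v|^p\,dy+\int_{B_r\cap\Om_F}|v|^q\,dy=o(r^{n-1})\,.
\end{equation}
If $x\in\partial\Om_B$, we also require that $\partial\Om_B$ has a tangent plane at $x$, in both the classical and the approximate sense, with inner normal $\nu$. All this holds a.e.\ on $S$. We take $r$ so small that $\overline B_r\subset\Om_0\sm\partial_N\Om$, that $\overline B_r\subset\Om$ if $x\in\Om$, and that $\overline B_r\subset\Om_B$ if $x\in\Om_B$. Let $B':=B_{(1-\e)r}(x)$, and let $\eta\in C_c^\infty(B_r;[0,1])$ equal $1$ near $\overline{B'}$, with $|\nabla\eta|\le2/(\e r)$. Set $D^+:=\{y\in B_r:(y-x)\cdot\nu>\e r\}$ and
$$
\begin{array}{lll}
H:=H(x,\nu)\,,&D^-:=\{y\in B_r:(y-x)\cdot\nu<-\e r\}&\hbox{ if }x\in\Om_B\,,\\[2pt]
H:=\Om_B\,,&D^-:=B_r\sm\overline\Om_B&\hbox{ if }x\in\partial\Om_B\,.
\end{array}
$$
For small $r$ we have $D^+\subset H$, and the ring $\Lambda:=B_r\sm(B'\cup D^+\cup D^-)$ has perimeter at most $C\e r^{n-1}$.

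\smallskip
\emph{Step 1. Rigid motions.} There are rigid motions $a^\pm$ and sets $\om^\pm\subset D^\pm$ such that
\begin{equation}\label{apm}
r^{-p}\int_{D^\pm\sm\om^\pm}|v-a^\pm|^p\,dy+\hn(\partial^*\om^\pm)=o(r^{n-1})\,.
\end{equation}
For the spherical caps, whose shape does not depend on $r$, this follows from Theorem~\ref{korn}, Remark~\ref{kornrem}, and (\ref{small}), since $\hn(J_v\cap D^\pm)=o(r^{n-1})$.

For $D^-$ in the case $x\in\partial\Om_B$ we take $\om^-:=\emptyset$. Away from $\partial_N\Om$, the function $v$ has no jump in the Lipschitz set $\Om_0\sm\overline\Om_B$. So, on each of countably many open sets covering $\partial\Om_B\sm\partial_N\Om$, its restriction to $\Om_0\sm\overline\Om_B$ has a $W^{1,p}$ extension $\tilde v$. Discarding a null set of points $x$, we have $\int_{B_r}|\nabla\tilde v|^p\,dy=o(r^{n-1})$. Then (\ref{apm}) is the Poincar\'e inequality, with $a^-$ the mean of $\tilde v$ if $x\in\Om$. If $x\in\partial\Om$ we take $a^-:=0$, which is possible because $\tilde v$ vanishes on $B_r\sm\Om$, a fixed fraction of $B_r$.

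Since $v$ has finite one-sided approximate limits at $x$, (\ref{apm}) implies that $\sup_{B_r}|a^\pm|$ stays bounded as $r\to0$.

\smallskip
\emph{Step 2. A separating set.} By (\ref{cut}) there are $g_k\in BV(B_r;[0,1])$ with
\begin{equation}\label{gk}
\limsup_{k\to\infty}\Big(|Dg_k|(B_r\sm\Ga_k)+\frac1r\int_{B_r}|g_k-\one_H|\,dy\Big)=o(r^{n-1})\,.
\end{equation}
If $x\in\partial\Om_B$, we apply the trace inequality in $BV(\Om_0\sm\overline\Om_B)$ to $\eta g_k$. As $\Ga_k\sub\overline\Om_B$, it shows that the integral on $B'\cap\partial\Om_B$ of the outer trace of $g_k$ has upper limit $o(r^{n-1})$. In this case we replace $g_k$ by $g_k\one_{\Om_B}$, and (\ref{gk}) remains true with $B'$ in place of $B_r$.

Let $\eta'$ be a cut-off function between $B_{(1-2\e)r}(x)$ and $B'$, with $|\nabla\eta'|\le2/(\e r)$. For small $r$ and large $k$ the variation of $\eta'g_k+(1-\eta')\one_H$ on $B'\sm\Ga_k$ is at most $C\e r^{n-1}$. By the coarea formula, one of its superlevel sets $E_k$, at a level in $(0,1)$, satisfies
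$$
\hn(B'\cap\partial^*E_k\sm\Ga_k)\le C\e r^{n-1}\,.
$$
It coincides with $H$ near $\partial B'$, and $E_k\subset\Om_B$ if $x\in\partial\Om_B$.

\smallskip
\emph{Step 3. The modified function.} In $B_r$ define
$$
v_k:=\begin{cases}
a^+&\hbox{in }B'\cap E_k\,,\\
a^-&\hbox{in }B'\sm E_k\,,\\
a^\pm+(1-\eta)(v-a^\pm)\one_{D^\pm\sm\om^\pm}&\hbox{in }D^\pm\sm B'\,,\\
0&\hbox{in }\Lambda\,.
\end{cases}
$$
If $x\in\partial\Om_B$, then $v_k=\eta a^-+(1-\eta)v$ on $B_r\sm\overline\Om_B$. This function has no jump there and vanishes outside $\Om$. So $v_k\in\V$ in all cases. By (\ref{small}), (\ref{apm}), and the bound on $a^\pm$, the first two terms in (\ref{claim}) are $o(r^{n-1})$, uniformly in $k$. Finally,
$$
J_{v_k}\cap\overline B_r\sub(J_v\cap\overline B_r\sm B')\cup\partial^*\Lambda\cup\partial^*\om^+\cup\partial^*\om^-\cup(B'\cap\partial^*E_k)\,,
$$
which gives the bound on the third term.
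\end{proof}

\subsection{Compactness and dependence on time}

\begin{theorem}\label{compV}
Let $\Ga_k\to\Ga$ in $\Rp$, and let $v_k\in\V$ satisfy $J_{v_k}\sub\Ga_k^N$ and $\sup_k|v_k|_\V<+\infty$. There are a subsequence and $v\in\V$, with $J_v\sub\Ga^N$, such that $v_k\to v$ in $L^{\dot q}(\Om_F)$ and in $L^{\bar q}(\partial_S\Om)$, and
\begin{equation}\label{lscI}
I(s,v)\le\liminf_{k\to\infty}I(s,v_k)\qquad\hbox{for every }s\in[0,T]\,.
\end{equation}
\end{theorem}

\begin{proof}
Apply Theorem~\ref{comp} in $\Om_0$, and call the limit $v$. By (\ref{OmS}), $v_k$ is bounded in $L^1$ on $\Om':=(\Om_0\sm\Om)\cup\Om_F\cup\Om_S$. If $|P_j\cap\Om'|>0$, Egorov's theorem shows that $a_k^j$ is bounded. By (\ref{conv}) there is exactly one such $j$. Passing to a subsequence and adding $\lim_ka_k^j$ to $v$ on $P_j$, we may assume that $a_k^j=0$ for this $j$. Thus $v_k\to v$ a.e.\ in $\Om'$. In particular $v=0$ outside $\Om$ and $v\in L^q(\Om_F)$.

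By Theorem~\ref{sep} a subsequence of $\Ga_k^N$ separates along $J_v$. Hence $J_v\sub\Ga^N$ and $v\in\V$. The two strong convergences follow from $\dot q<q$, from (\ref{OmS}), and from the compactness of the trace. We obtain (\ref{lscI}) from (H1), (H2), and Theorem~\ref{comp} applied on $\Om$ to $\psi(s)+v_k$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{existmin}]
Let $(\psi(t)+v_k,\Ga_k)$ be a minimizing sequence. By (\ref{coerc}), $|v_k|_\V$ and $\hn(\Ga_k^N)$ are bounded. By Theorem~\ref{helly} we may assume that $\Ga_k\to\Ga$, and $\Ga_0\sub\Ga^N$ by Remark~\ref{const}. Let $v$ be given by Theorem~\ref{compV}. By (\ref{lscK}) and (\ref{lscI}), the pair $(\psi(t)+v,\Ga\cup\Ga_0)$ is a minimizer.
\end{proof}

\begin{lemma}\label{time}
For every $R$ there is $\varrho_R\in L^1(0,T)$ such that
\begin{equation}\label{AC}
|I(t,v)-I(s,v)|\le\int_s^t\varrho_R\,d\tau\qquad\hbox{for }s<t\,,\ |v|_\V\le R\,.
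\end{equation}
There is a null set $N\subset[0,T]$, containing $0$ and $T$, such that for $t\notin N$
\begin{equation}\label{diff}
\lim_{h\to0}\frac{I(t+h,v)-I(t,v)}h=\PP(t,\psi(t)+v)\,,
\end{equation}
uniformly on each set $\V_R:=\{v\in\V:|v|_\V+\hn(J_v)\le R\}$.
\end{lemma}

\begin{proof}
Inequality (\ref{AC}) follows from (\ref{OmS}), (H3), the bounds on the differentials, and the absolute continuity of $\psi$.

We prove (\ref{diff}) for the term $\F$ and for integer $R$. The term $\G$ is treated in the same way, and for $\W$ only the second half of the argument is needed. With $u:=\psi(t)+v$ and $\Delta:=\psi(t+h)-\psi(t)$, there is $\vartheta\in[0,1]$ such that
$$
\F(t+h)(u+\Delta)-\F(t)(u)=\int_t^{t+h}\dot\F(s)(u+\Delta)\,ds+\langle\partial\F(t)(u+\vartheta\Delta),\Delta\rangle\,.
$$
The set $\mathcal C:=\psi([0,T])+\V_R$ lies in a ball of $L^q(\Om_F)$, of radius $R'$ say. It is relatively compact in $L^{\dot q}(\Om_F)$ by Theorems~\ref{helly} and~\ref{compV}. Let $t$ be a point of differentiability of $\psi$ at which the bounds in (H3) hold. Let it also be a Lebesgue point of $\lambda_{R'}$, and of $s\mapsto\dot\F(s)(z)$ for all $z$ in a countable dense subset of $\mathcal C$. The functionals $h^{-1}\int_t^{t+h}\dot\F(s)\,ds$ are equi-Lipschitz on $\mathcal C$ and converge to $\dot\F(t)$ on a dense subset, hence uniformly. So the first term, divided by $h$, tends to $\dot\F(t)(u)$ uniformly.

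For the second term we use \cite[Lemma 4.9 and Remark 4.10]{DFT}. These state that, for an integral functional $\mathcal J$ such as $\W$, $\F(t)$, or $\G(t)$, one has $\partial\mathcal J(z_k+y_k)-\partial\mathcal J(z_k)\wto0$ whenever $z_k$ is bounded and $y_k\to0$ strongly in the relevant Lebesgue space. Since $\Delta/h\to\dot\psi(t)$ strongly, the second term, divided by $h$, tends to $\langle\partial\F(t)(u),\dot\psi(t)\rangle$ uniformly.
\end{proof}

\subsection{Convergence of minima}

\begin{theorem}\label{convmin}
Let $(v_k,\Ga_k)$ be stable at time $t_k$, with $t_k\to t$ and $\Ga_k\to\Ga$. Take the subsequence and the function $v$ of Theorem~\ref{compV}. Then $(v,\Ga)$ is stable at time $t$ and
\begin{equation}\label{convI}
\lim_{k\to\infty}I(t_k,v_k)=\lim_{k\to\infty}I(t,v_k)=I(t,v)\,.
\end{equation}
\end{theorem}

\begin{proof}
Given $w\in\V$, let $w_k$ be provided by Theorem~\ref{transfer}. By stability, $I(t_k,v_k)\le I(t_k,w_k)+\K(J_{w_k}\sm\Ga_k)$. By (\ref{AC}) we may replace $t_k$ by $t$ on both sides, with an error tending to $0$. Together with (\ref{lscI}) this gives
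$$
I(t,v)\le\liminf_{k\to\infty}I(t,v_k)\le\limsup_{k\to\infty}I(t,v_k)\le I(t,w)+\K(J_w\sm\Ga)\,.
$$
This is (\ref{stable}), and the choice $w=v$ yields (\ref{convI}).
\end{proof}

\section{THE DISCRETE-TIME PROBLEMS}\label{discrete}

Let $0=t_k^0<\dots<t_k^k=T$ be subdivisions with mesh tending to $0$, and let $v_0:=u_0-\psi(0)$. Starting from $(v_k^0,\Ga_k^0):=(v_0,\Ga_0)$, we use Theorem~\ref{existmin} to choose $(v_k^i,\Ga_k^i)$ as a solution of
$$
\min\{I(t_k^i,v)+\K(\Ga):\Ga_k^{i-1}\sub\Ga\in\Rp,\ v\in\V,\ J_v\sub\Ga^N\}\,.
$$
Each pair is stable at time $t_k^i$, so $|v_k^i|_\V\le R_0$. Let $\tau_k(t)$, $v_k(t)$, $\Ga_k(t)$ denote $t_k^i$, $v_k^i$, $\Ga_k^i$ for the last $i$ with $t_k^i\le t$, and set
$$
E_k(t):=I(\tau_k(t),v_k(t))+\K(\Ga_k(t))\,,\qquad\theta_k(t):=\PP(t,\psi(t)+v_k(t))\,.
$$

\begin{lemma}\label{estimate}
With $\varrho:=\varrho_{R_0}$ and $E_0:=\E(0)(u_0,\Ga_0)$, we have $|\theta_k|\le\varrho$ a.e.\ and
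\begin{equation}\label{discr}
E_k(t)\le E_0+\int_0^{\tau_k(t)}\theta_k(s)\,ds\,.
\end{equation}
Moreover $\hn(\Ga_k(t)^N)$ is bounded in $k$ and $t$.
\end{lemma}

\begin{proof}
By Lemma~\ref{time}, on $(t_k^{i-1},t_k^i)$ the function $\theta_k$ is the a.e.\ derivative of the absolutely continuous function $I(\cdot,v_k^{i-1})$, and $|\theta_k|\le\varrho$. The pair $(v_k^{i-1},\Ga_k^{i-1})$ competes at step $i$, so
$$
E_k(t_k^i)-E_k(t_k^{i-1})\le I(t_k^i,v_k^{i-1})-I(t_k^{i-1},v_k^{i-1})=\int_{t_k^{i-1}}^{t_k^i}\theta_k(s)\,ds\,.
$$
Summation gives (\ref{discr}). The bound on the cracks follows from (\ref{discr}) and (\ref{coerc}).
\end{proof}

\section{PROOF OF THE MAIN RESULT}\label{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
By Lemma~\ref{estimate} and Theorem~\ref{helly} we can pass to a subsequence such that $\Ga_k(t)\to\Ga(t)$ for every $t$. The limit is determined only outside $\partial_N\Om$, and we set $\Ga(t)\cap\partial_N\Om:=\Ga_0\cap\partial_N\Om$. Then (b) holds. By Remark~\ref{const} and Theorem~\ref{lsc} we may take $\Ga(0)=\Ga_0$.

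Let $\theta:=\limsup_k\theta_k$, which belongs to $L^1(0,T)$. Following \cite{DFT}, for each $t>0$ we select a subsequence depending on $t$. We require that Theorems~\ref{compV} and~\ref{convmin} apply to it, with limit $v(t)$, and that $\theta_k(t)\to\theta(t)$ along it if $t\notin N$. We set $v(0):=v_0$ and $u(t):=\psi(t)+v(t)$. Then $(v(t),\Ga(t))$ is stable for every $t$, which is (a).

It remains to prove (c). By (\ref{lscK}), (\ref{convI}), (\ref{discr}), and Fatou's lemma,
\begin{equation}\label{upper}
E(t)\le\limsup_{k\to\infty}E_k(t)\le E_0+\int_0^t\theta(s)\,ds\,.
\end{equation}
Next we compare $\theta$ with the power by means of difference quotients, as in \cite{FMi}. Let $t\notin N$. The functions $v_k(t)$ lie in a fixed set $\V_R$, so by (\ref{diff})
$$
\theta_k(t)\le\frac{I(t,v_k(t))-I(t-h,v_k(t))}h+o(1)\qquad\hbox{as }h\to0^+\,,
$$
uniformly in $k$. We pass to the limit along the subsequence selected for $t$, using (\ref{convI}) at time $t$ and (\ref{lscI}) at time $t-h$. Letting then $h\to0$, we get
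\begin{equation}\label{thetaP}
\theta(t)\le\PP(t,u(t))\,.
\end{equation}

For $s<t$ the pair $(v(t),\Ga(t))$ competes in the stability condition at time $s$. Therefore
\begin{equation}\label{lower}
E(t)-E(s)\ge I(t,v(t))-I(s,v(t))\ge-\int_s^t\varrho\,d\tau\,.
\end{equation}
So $t\mapsto E(t)+\int_0^t\varrho\,d\tau$ is nondecreasing. It follows that $E$ is differentiable a.e.\ and that $E(t)-E_0\ge\int_0^t\dot E\,ds$. Dividing the first inequality in (\ref{lower}) by $t-s$ and using (\ref{diff}), we find $\dot E(t)\ge\PP(t,u(t))$ for a.e.\ $t$. With (\ref{thetaP}) and (\ref{upper}) this gives
\begin{equation}\label{balance}
E(t)-E_0\ge\int_0^t\dot E\,ds\ge\int_0^t\theta\,ds\ge E(t)-E_0
\end{equation}
for every $t$. Hence $E$ is absolutely continuous and $\dot E(t)=\theta(t)=\PP(t,u(t))$ for a.e.\ $t$.
\end{proof}

\section{CONVERGENCE OF THE DISCRETE ENERGIES}

Although the displacements were obtained along subsequences depending on $t$, the energies converge along a single one.

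\begin{theorem}
Along any subsequence such that $\Ga_k(t)\to\Ga(t)$ for every $t$, the evolution constructed in Section~\ref{proof} satisfies
$$
I(\tau_k(t),v_k(t))\to\E^{el}(t)(u(t))\,,\qquad\K(\Ga_k(t))\to\K(\Ga(t))
$$
for every $t\in[0,T]$.
\end{theorem}

\begin{proof}
By Theorem~\ref{convmin}, every subsequence of $I(\tau_k(t),v_k(t))$ has a further subsequence converging to $\min\{I(t,w):w\in\V,\ J_w\sub\Ga(t)^N\}$. This minimum is $\E^{el}(t)(u(t))$, which proves the first limit. By (\ref{upper}) and (\ref{balance}) we have $\limsup_kE_k(t)=E(t)$. The second limit now follows from (\ref{lscK}).
\end{proof}

\end{document}
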